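\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} }{\hfill$\square$\par\medbreak}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\en}{\mathsf e}
\newcommand{\db}{\bar\partial}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bf Scattering for wave equations with monotone damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large-time behavior of waves in $\R^n$, $n\ge 2$, under a damping
$b(t,x)g(u_t)$, where $g$ is any continuous, odd, nondecreasing function and $b$ is positive and
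nonincreasing in time. A parameter $\mu_b$ records how far $b$ is from being invariant under
dilations, rotations and translations. When $\mu_b$ is finite, we show that every solution of
finite energy converges, in the energy norm, to a free wave. The data need not be small, symmetric,
regular or localized, and no growth condition is imposed on $g$. For the damping $|u_t|^{p-1}u_t$,
this yields scattering in the energy space for all $p>1+2/(n-1)$. An example shows that the
conclusion may fail when $\mu_b=\infty$. The parameter $\mu_b$ is modeled on one used by
Alabau-Boussouira, Cannarsa and Leugering for degenerate wave equations. Monotonicity provides half
a derivative along dilations and rotations, and this is enough to keep the energy within a bounded
distance of the light cone.
\end{abstract}

\medskip
{\bf Abbreviated title}. Scattering with monotone damping

\section{Introduction}

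Nonlinear friction is a basic mechanism of dissipation in acoustics and in the mechanics of
vibrating bodies. In an unbounded medium it competes with dispersion. The amplitude of a wave
decreases as the wave spreads, a superlinear friction then becomes weak, and part of the energy may
never be absorbed. One expects the surviving part to travel as an undamped wave. We address this
question for the equation
\begin{equation}\label{eq}
u_{tt}-\Delta u+b(t,x)\,g(u_t)=0\quad\mbox{in}\;\;]0,\infty[\times\R^n,\qquad n\ge2 .
\end{equation}
A solution $u$ is called \emph{asymptotically free} if there is a finite-energy solution $\phi$ of
$\phi_{tt}-\Delta\phi=0$ such that
\begin{equation}\label{free}
\lim_{t\to\infty}\int_{\R^n}\big(|u_t-\phi_t|^2+|\nabla u-\nabla\phi|^2\big)dx=0 .
\end{equation}

\medskip
For linear $g$ and decaying $b$, results of this kind go back to Mochizuki \cite{Mo}; see also
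\cite{MN}. The nonlinear theory has centered on the model
\begin{equation}\label{power}
u_{tt}-\Delta u+|u_t|^{p-1}u_t=0 ,
\end{equation}
which is well posed in the energy space for all $p>1$ by the work of Lions and Strauss \cite{LS}.
Decay of the energy has been studied in \cite{MM,TY,KMS}, among others. Mochizuki and Motai
\cite{MM} showed that, for $p>1+2/(n-1)$, there are solutions whose energy does not tend to zero,
and so the problem of describing such solutions arises in this whole range. Motai and Mochizuki
\cite{MoM} obtained \eqref{free} under further restrictions on $p$ and $n$. Todorova, U\u{g}urlu and
Yordanov \cite{TUY} proved scattering for radial solutions when $n=p=3$. Wakasa and Yordanov
\cite{WY} established global space-time bounds for radial solutions when $n=3$ and $p\ge3$.

\medskip
These results use space-time estimates which make the damping a perturbation for large times. That
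approach meets two obstacles. When $p$ is close to $1+2/(n-1)$, general free waves of finite energy
do not disperse fast enough. When $p$ is large, the equation is supercritical even with respect to
the a priori bound on second derivatives, and the propagation of higher regularity for nonradial
solutions is listed as an open problem in \cite{WY}. As far as we know, \eqref{free} for general
large data has remained open at both ends of the range.

\medskip
In this paper we prove that \emph{every finite-energy solution of \eqref{eq} is asymptotically free}
(Theorem~\ref{th:main}). We only assume that $g$ is continuous, odd and nondecreasing, that $b$ is
positive and nonincreasing in time, and that
\begin{equation}\label{mu}
\mu_b:=\sup_{t\ge0,\;x\in\R^n}\frac{(1+t)|b_t(t,x)|+(1+|x|)|\nabla b(t,x)|}{b(t,x)}
\end{equation}
is finite. In particular, the scattering problem for \eqref{power} is settled for all
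$p>1+2/(n-1)$ and all $n\ge 2$. The theorem also covers dampings that have no homogeneity at all,
such as those with dead zones, saturation or exponential growth.

\medskip
The parameter $\mu_b$ is modeled on one in the work of Alabau-Boussouira, Cannarsa and Leugering \cite{ACL} on the
control of $u_{tt}-(a(x)u_x)_x=0$. They observed that the dilation multiplier $xu_x$ does not
require $a$ to be homogeneous. A bound on $\mu_a=\sup x|a'(x)|/a(x)$ suffices, provided that the
dilation is combined with the multiplier $u$ and the remainders are handled by Poincar\'e's
inequality. Dilations, the multiplier $u$ and Poincar\'e's inequality also appear in our proof, with \eqref{mu} in place of $\mu_a$.

One difference is essential. Since $g$ need not be differentiable, we compare $u$ with the finite
dilation $e^{-h}u(e^ht,e^hx)$. The factor $e^{-h}$ leaves the velocity unscaled, so this function
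solves \eqref{eq} with the same $g$ and with a coefficient that differs from $b$ by a relative error
$O(h)$. That error is paid for by the dissipation. We thus gain only half a derivative along
dilations, but we gain it uniformly in time and for every $g$. The main new estimate,
Lemma~\ref{le:flux}, turns this into a bound for the energy that can drift away from the light cone.

Several other tools are borrowed. Comparing a solution with its dilates is an idea of B\'enilan and
Crandall \cite{BC} for homogeneous equations; see also \cite{TY} for \eqref{power}. The vector
fields are those of Klainerman \cite{Kl}, energy weights depending on $t-|x|$ are due to Alinhac
\cite{Al}, and radiation fields to Friedlander \cite{Fr}. We prove all that we need about them.

\medskip
Section 2 contains the assumptions and two facts about function spaces. In Section 3 we construct
the solutions and show that their energy stays near the light cone. Section 4 is devoted to the
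scattering theorem, to the scattering states, and to a counterexample with $\mu_b=\infty$.

\section{Assumptions and preliminaries}

\subsection{Assumptions}
Throughout the paper $n\ge2$ and, except in Section~\ref{se:failure},
\begin{equation}\label{hp}
\begin{cases}
(i)& g\in\mathcal C(\R)\ \mbox{is odd and nondecreasing},\\
(ii)& b\in\mathcal C^1([0,\infty[\times\R^n),\quad b>0,\quad b_t\le0,\\
(iii)& \mu_b<\infty .
\end{cases}
\end{equation}
We set $G(y)=yg(y)$ and $\Gamma(y)=\int_0^yg(z)\,dz$.

\begin{remark}\label{re:hp}\rm
The following facts will be used repeatedly.
\begin{enumerate}
\item The function $\Gamma$ is even and convex, and $0\le\Gamma\le G$. Evaluating its tangent line
at $y$ at the points $\pm z$, we get
\begin{equation}\label{young}
|g(y)z|\le G(y)+\Gamma(z)\qquad\forall\,y,z\in\R .
\end{equation}
For $\eta>0$, distinguishing the cases $|y|\le\eta$ and $|y|>\eta$, we also get
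\begin{equation}\label{eta}
|g(y)|\le g(\eta)+\frac{G(y)}{\eta},\qquad g(\eta)|y|\le\eta g(\eta)+G(y).
\end{equation}
\item For each $\lambda>1$ there is $C_\lambda$ such that $b(t,x)\le C_\lambda b(t',x')$ whenever
$\frac{1+t}{1+t'}$ and $\frac{1+|x|}{1+|x'|}$ belong to $[1/\lambda,\lambda]$. To see this, integrate
the derivative of $\log b$ along a time segment, a radial segment and an arc of a circle.
\item Fix $\omega_0\in\Sph$ and set $\beta(t)=b(t,t\omega_0)$. We say that the damping is
\emph{short range} if
\begin{equation}\label{SR}
\int_1^\infty\beta(t)\,t^{n-1}\,G\big(\eta\,t^{-\frac{n-1}2}\big)\,dt<\infty
\end{equation}
for some $\eta>0$. By item 2 and a linear change of the variable $t$, \eqref{SR} then holds for all
$\eta>0$. By item 2 again, this property depends neither on $\omega_0$ nor on the origin of time.
\end{enumerate}
\end{remark}

\begin{example}\label{exa:power}\rm
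Let $p>0$ and $\delta\ge0$. The functions $g(y)=|y|^{p-1}y$ and
$b=\big(1+t+\sqrt{1+|x|^2}\big)^{-\delta}$ satisfy \eqref{hp}. This damping is short range exactly
when $(n-1)(p-1)>2(1-\delta)$.
\end{example}

\subsection{Function spaces}
We denote by $\|\cdot\|$ the norm of $L^2(\R^n)$, and integrals in $dx$ with no domain are taken
over $\R^n$. The energy space $\mathcal H$ is the completion of
$\mathcal C_c^\infty(\R^n)\times\mathcal C_c^\infty(\R^n)$ for the norm
$(\|\nabla u_0\|^2+\|u_1\|^2)^{1/2}$. A \emph{free wave} is a solution of
$\Box\phi:=\phi_{tt}-\Delta\phi=0$ with data in $\mathcal H$. We write
\[
r=|x|,\qquad\omega=\frac x{|x|},\qquad s=t-r,\qquad S=t\partial_t+x\cdot\nabla,
\]
and, for a function $w(t,x)$,
\[
\partial w=(w_t,\nabla w),\qquad\db w=\nabla w+\omega w_t,\qquad
\en_w=\frac12|\partial w|^2,\qquad E_w(t)=\int\en_w\,dx .
\]
If $A$ is a skew-symmetric matrix, then
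\begin{equation}\label{fields}
Sw=x\cdot\db w+sw_t,\qquad Ax\cdot\nabla w=Ax\cdot\db w .
\end{equation}
With $\Omega_{ij}=x_i\partial_j-x_j\partial_i$, Lagrange's identity therefore gives
\begin{equation}\label{lagrange}
r^2|\db w|^2=(x\cdot\db w)^2+\sum_{i<j}(\Omega_{ij}w)^2 .
\end{equation}

\begin{proposition}\label{pr:poincare}
Let $0<R\le t$ and let $w\in H^1(\R^n)$ vanish for $|x|>t$. Then
\begin{equation}\label{poincare}
\int_{\{0<s<R\}}w^2\,dx\le R^2\int_{\{0<s<R\}}|\nabla w|^2dx .
\end{equation}
In particular, $\|w\|\le t\|\nabla w\|$.
\end{proposition}
\begin{Proof}
For $t-R<r<t$ and almost every $\omega$, the Cauchy--Schwarz inequality yields
$r^{n-1}w(r\omega)^2\le R\int_r^t|\nabla w(\rho\omega)|^2\rho^{n-1}d\rho$. Integrate in $r$ and
$\omega$.
\end{Proof}

Next, let $X=L^2(\R\times\Sph)$, with variables $(s,\omega)$. For $F\in X$ define
\[
J_tF(x)=r^{-\frac{n-1}2}F(t-r,\omega)\,(1,-\omega)\in\R^{1+n},
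\qquad\mbox{so that}\qquad\|J_tF\|^2=2\int_{\{s<t\}}F^2\,ds\,d\omega .
\]
To each $\Psi\in\mathcal C_c^\infty(\R\times\Sph)$ we associate the function
\begin{equation}\label{psi}
\psi(t,x)=r^{-\frac{n-1}2}\Psi(t-r,\omega),
\end{equation}
which is smooth for large $t$ and supported where $|s|\le C$. We have
$\Box\psi=r^{-\frac{n+3}2}\big(\frac{(n-1)(n-3)}4\Psi-\Delta_\omega\Psi\big)$. Hence, for large $t$,
\begin{equation}\label{approx}
\|\Box\psi(t)\|\le Ct^{-2},\qquad\|\partial\psi(t)-J_t\Psi_s\|\le Ct^{-1}.
\end{equation}
Moreover, the support of $\psi(t)$ has volume $O(t^{n-1})$, and there $b\le C\beta(t)$ and
$|\psi_t|\le Ct^{-(n-1)/2}$. Therefore
\begin{equation}\label{approx2}
t\mapsto\int b\,\Gamma(\psi_t)\,dx\quad\mbox{is integrable at infinity if the damping is short range.}
\end{equation}
The functions $\Psi_s$ form a dense subspace of $X$, because an element of $X$ that is orthogonal to
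all of them does not depend on $s$.

\begin{proposition}\label{pr:free}
For each $F\in X$ there is a free wave $\phi_F$ such that $\|\partial\phi_F(t)-J_tF\|\to0$ as
$t\to\infty$.
\end{proposition}
\begin{Proof}
If $F=\Psi_s$, then \eqref{approx} and Duhamel's formula provide a free wave $\phi_F$ with
$\|\partial(\phi_F-\psi)(t)\|\to0$, and $\phi_F$ has the required property. The map $F\mapsto\phi_F$
is linear and $\|\partial\phi_F(t)\|^2=2\|F\|_X^2$ for all $t$. Since $\|J_tF\|^2\le2\|F\|_X^2$, the
assertion extends to $X$ by density.
\end{Proof}

\section{Concentration near the light cone}

\subsection{Well-posedness}
Call a function $w$ \emph{regular} if, on each bounded time interval, it has bounded support and its
derivatives of order at most two belong to $L^\infty_tL^2_x$. For such a function and any Lipschitz
function $m$ on $\R$, multiplying $\Box w$ by $m(s)w_t$ and integrating by parts gives
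\begin{equation}\label{mult}
\frac d{dt}\int m(s)\,\en_w\,dx=\int m(s)\,w_t\,\Box w\,dx+\frac12\int m'(s)\,|\db w|^2dx .
\end{equation}
Here we have used the identity $\en_w+w_t\,\omega\cdot\nabla w=\frac12|\db w|^2$.

\begin{proposition}\label{pr:wp}
Assume \eqref{hp}, and let $u_0,u_1\in\mathcal C_c^\infty(\R^n)$ be supported in $\{|x|\le R_0\}$.
Then \eqref{eq} has a unique regular solution $u$ with data $(u_0,u_1)$. It vanishes for
$|x|>t+R_0$ and satisfies
\begin{equation}\label{dissip}
E_u'(t)=-D(t),\qquad\mbox{where}\quad D(t):=\int b\,G(u_t)\,dx .
\end{equation}
For any two regular solutions $u$ and $\tilde u$, the function $E_{u-\tilde u}$ is nonincreasing.
\end{proposition}
\begin{Proof}
The last two assertions, and hence uniqueness, follow from \eqref{mult} with $m=1$ and the
monotonicity of $g$.

For existence, truncate and mollify $g$ to obtain smooth, odd, nondecreasing, globally Lipschitz
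functions $g_k$ that converge to $g$ locally uniformly. The corresponding problems are Lipschitz
perturbations of the wave equation, so they have regular solutions $u^k$ with the stated support.
Each first derivative $w=\partial_ju^k$, where $\partial_0=\partial_t$, solves
\[
\Box w+b\,g_k'(u^k_t)\,w_t=-(\partial_jb)\,g_k(u^k_t),
\]
and the right-hand side is bounded in absolute value by $\mu_b|\Box u^k|$. Since $g_k'\ge0$, the
energy estimate and Gronwall's lemma bound the second derivatives of $u^k$ in $L^\infty(0,T;L^2)$,
uniformly in $k$, for every $T$. By the theorems of Rellich and Ascoli, a subsequence converges to
a regular function $u$, and $u^k_t\to u_t$ almost everywhere. The terms $bg_k(u_t^k)=-\Box u^k$ are
bounded in $L^\infty(0,T;L^2)$ and converge almost everywhere to $bg(u_t)$. So $u$ solves \eqref{eq}.
\end{Proof}

By the last assertion of Proposition~\ref{pr:wp}, the map $(u_0,u_1)\mapsto\partial u$ extends
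continuously to all of $\mathcal H$, with values in the bounded continuous functions from
$[0,\infty[$ to $L^2$. This defines the \emph{finite-energy solutions}. They satisfy \eqref{eq} in
the sense of distributions, because \eqref{dissip} and \eqref{eta} make the approximating damping
terms locally equi-integrable. For \eqref{power} they are the solutions of \cite{LS}.

\medskip
From here to the end of Lemma~\ref{le:compact}, $u$ is a fixed solution as in
Proposition~\ref{pr:wp}. We translate time so that the data are given at $t_0=\max\{1,R_0\}$, and we
keep the names $u$ and $b$. Then $u$ vanishes for $s<0$, and
\begin{equation}\label{mu2}
t|b_t|+(1+|x|)|\nabla b|\le t_0\,\mu_b\,b\quad\mbox{for }t\ge t_0,\qquad\quad
\int_{t_0}^\infty D(t)\,dt\le E_u(t_0).
\end{equation}
Constants $C$ may depend on $u$, $b$, $g$ and $n$, but on nothing else.

\subsection{The flux estimate}
For $0\le h\le1$ we consider the following three families of functions on $[t_0,\infty[\times\R^n$:
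\[
\begin{array}{lll}
\mbox{dilations:}&u^h=e^{-h}u(e^ht,e^hx),&b^h=e^h\,b(e^ht,e^hx),\\[2pt]
\mbox{rotations:}&u^h=u(t,e^{hA}x),&b^h=b(t,e^{hA}x),\\[2pt]
\mbox{translations:}&u^h=u(t+h\tau,x+hy),&b^h=b(t+h\tau,x+hy).
\end{array}
\]
Here $A$ is skew-symmetric with operator norm at most $1$, $0\le\tau\le1$ and $|y|\le1$. In all
three cases
\[
\Box u^h+b^hg(u^h_t)=0 .
\]

\begin{lemma}\label{le:half}
For each of these families, $w^h=u^h-u$ satisfies
\begin{align}
\|\partial w^h(t)\|^2&\le Ch\qquad\forall\,t\ge t_0,\label{half1}\\
\int_{t_0}^\infty\!\!\int_{\{0<s<R\}}|\db w^h|^2\,dx\,dt&\le CRh\qquad\forall\,R>0.\label{half2}
\end{align}
\end{lemma}
\begin{Proof}
By \eqref{mu2} we have $|\partial_h\log b^h|\le C$, so $|b^h-b|\le Ch\min\{b,b^h\}$. The
monotonicity of $g$ and \eqref{young} give, almost everywhere,
\begin{align*}
w^h_t\,\Box w^h&=-b\big(g(u^h_t)-g(u_t)\big)(u^h_t-u_t)-(b^h-b)\,g(u^h_t)\,(u^h_t-u_t)\\
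&\le Ch\big(b^hG(u^h_t)+b\,G(u_t)\big).
\end{align*}
The energy identities for $u$ and $u^h$, together with $E_{u^h}(t_0)\le E_u(t_0)$, show that the
integral of the last expression over $[t_0,\infty[\times\R^n$ is at most $Ch$.

On $[t_0,3t_0]$ the map $t\mapsto\partial u(t)$ is Lipschitz in $L^2$ and bounded in $H^1$, with
bounded support. Hence $E_{w^h}(t_0)\le Ch^2$. Now \eqref{half1} follows from \eqref{mult} with
$m=1$. For \eqref{half2}, use \eqref{mult} with $m(s)=\min\{1,\max\{0,1-s/R\}\}$, whose derivative
equals $-1/R$ on $]0,R[$ and vanishes outside $[0,R]$.
\end{Proof}

Let $Z=S-1$ in the case of dilations and $Z=Ax\cdot\nabla$ in the case of rotations. Then
$\partial_hu^h=Zu^h=Zu+Zw^h$. Integrating in $h$, we find
\begin{equation}\label{Zu}
Zu=\frac{w^h}{h}-\frac1h\int_0^hZw^\sigma\,d\sigma\qquad(0<h\le1).
\end{equation}
For these two families $w^h$ vanishes for $s<0$, so Proposition~\ref{pr:poincare} applies to it.
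By \eqref{fields},
\begin{equation}\label{Zw}
|Zw^h|\le t\,|\db w^h|+s\,|w^h_t|+|w^h|\qquad\mbox{for }s\ge0 .
\end{equation}

\begin{lemma}\label{le:flux}
For all $T\ge t_0$ and $0<R\le T/2$,
\begin{equation}\label{flux}
\frac1R\int_T^\infty\!\!\int_{\{0<s<R\}}|\db u|^2\,dx\,dt\le C\Big(\frac RT\Big)^{1/2}.
\end{equation}
\end{lemma}
\begin{Proof}
Let $\|\cdot\|_K$ be the $L^2$ norm on $K=\{T<t<2T,\;0<s<R\}$. From \eqref{poincare} and
\eqref{half1} we get
\[
\|w^h\|_K^2+\|s\,w^h_t\|_K^2\le CR^2Th .
\]
Together with \eqref{Zw} and \eqref{half2}, this gives $\|Zw^\sigma\|_K^2\le CT^2R\,\sigma$. So
\eqref{Zu} and Minkowski's inequality yield
\[
\|Zu\|_K^2\le C\Big(\frac{R^2T}{h}+T^2Rh\Big).
\]
Choosing $h=(R/T)^{1/2}$, we obtain $\|Zu\|_K^2\le C(RT)^{3/2}$ for $Z=S-1$ and for $Z=\Omega_{ij}$.

By \eqref{fields} we have $x\cdot\db u=(S-1)u+u-su_t$, and by \eqref{poincare} we have
$\|u\|_K^2+\|su_t\|_K^2\le CR^2T$. Since $r\ge T/2$ on $K$, identity \eqref{lagrange} gives
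\[
\|\db u\|_K^2\le CT^{-2}\big((RT)^{3/2}+R^2T\big)\le CR^{3/2}T^{-1/2}.
\]
Apply this bound with $2^jT$ in place of $T$ and sum over $j\ge0$.
\end{Proof}

\subsection{Decay of the interior energy}
Estimate \eqref{flux} is useful once the energy lies in a shell whose width $R$ is small compared
with $T$. The next two lemmas show that this does happen.

\begin{lemma}\label{le:L2}
As $t\to\infty$, we have $\|u(t)\|+\|Su(t)\|=o(t)$.
\end{lemma}
\begin{Proof}
Let $T_k\to\infty$ and set $u^k(t,x)=T_k^{\frac n2-1}u(T_kt,T_kx)$. These functions have bounded
energy and vanish for $|x|>t$. By Proposition~\ref{pr:poincare} and the theorems of Rellich and
Ascoli, a subsequence converges in $L^2(\R^n)$, locally uniformly in $t>0$, to a function $w$. This
function vanishes for $|x|>t$ and satisfies $\partial w\in L^\infty(0,\infty;L^2)$. Since
$\|u^k(1)\|=\|u(T_k)\|/T_k$, the estimate for $\|u(t)\|$ will follow if we show that $w=0$.

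We have $\Box u^k+b_k\,g_k(u^k_t)=0$, where now
\[
b_k(t,x)=\frac{b(T_kt,T_kx)}{\beta(T_k)},\qquad
g_k(y)=T_k^{\frac n2+1}\beta(T_k)\,g\big(T_k^{-\frac n2}y\big).
\]
Let $Q$ be any compact subset of $\mathcal O=\{t>0,\;x\ne0\}$. By Remark~\ref{re:hp}-2, the
functions $b_k$ are bounded on $Q$ from above and from below by positive constants, uniformly for
large $k$. The dissipation is invariant under this change of scale. So, with $G_k(y)=yg_k(y)$ and a
constant $c>0$ depending on $Q$,
\begin{equation}\label{small}
c\iint_QG_k(u^k_t)\,dx\,dt\le\int_{cT_k}^\infty D(t)\,dt\longrightarrow0 .
\end{equation}
We distinguish two cases, and in both we apply \eqref{eta} to $g_k$.

Suppose first that $\liminf_kg_k(\eta)>0$ for every $\eta>0$. The second inequality in \eqref{eta}
and \eqref{small} show that $u^k_t\to0$ in $L^1(Q)$. So $w$ does not depend on $t$. As $w(t,x)=0$
for $t<|x|$, we get $w=0$.

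Otherwise, $g_k(\eta)\to0$ along a subsequence for some $\eta>0$. The first inequality in
\eqref{eta} and \eqref{small} show that $\Box u^k\to0$ in $L^1(Q)$, so $\Box w=0$ in $\mathcal O$.
Since $n\ge2$, there are smooth functions $\zeta_j(x)$, equal to $1$ near the origin, that tend to
$0$ in $H^1(\R^n)$. Multiplying test functions by $1-\zeta_j$ and using
$\partial w\in L^\infty_tL^2_x$, we see that $\Box w=0$ in the whole half-space $t>0$. Thus $w$ is a
free wave, and $\partial w$ extends continuously in $L^2$ to $t=0$. As $\partial w(t)$ is supported
in $\{|x|\le t\}$, we have $\partial w(0)=0$. Hence $w=0$ in this case too.

It remains to estimate $Su$. Consider the dilations and fix $h\in\,]0,1]$. By the first part of the
proof, $\|w^h(t)\|=o(t)$. By \eqref{Zw}, Proposition~\ref{pr:poincare} and \eqref{half1},
$\|Zw^\sigma(t)\|\le Ct\sqrt h$ for $\sigma\le h$. So \eqref{Zu} gives
$\limsup_{t\to\infty}\|(S-1)u(t)\|/t\le C\sqrt h$. Now let $h\downarrow0$.
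\end{Proof}

\begin{lemma}\label{le:interior}
As $T\to\infty$,
\begin{equation}\label{interior}
\int_T^{2T}\!\!\int\frac st\,\en_u\,dx\,dt=o(T).
\end{equation}
\end{lemma}
\begin{Proof}
We first show that
\begin{equation}\label{Gamma}
\lim_{t\to\infty}\;2t\int b\,\Gamma\Big(\frac u{2t}\Big)dx=0 .
\end{equation}
Let $t\ge t_1\ge t_0$ and write $u(t)=u(t_1)+\int_{t_1}^tu_t\,d\tau$. The convexity of $\Gamma$,
Jensen's inequality and $\Gamma(0)=0$ give
\[
2t\,\Gamma\Big(\frac{u(t)}{2t}\Big)\le t\,\Gamma\Big(\frac{u(t_1)}t\Big)
+\int_{t_1}^t\Gamma(u_t(\tau))\,d\tau .
\]
Since $b_t\le0$ and $\Gamma\le G$, it follows that
\begin{equation}\label{Gamma2}
2t\int b\,\Gamma\Big(\frac u{2t}\Big)dx\le
\int b(t_1,x)\,t\,\Gamma\Big(\frac{u(t_1,x)}t\Big)dx+\int_{t_1}^\infty D(\tau)\,d\tau .
\end{equation}
For each $y$, the quantity $t\,\Gamma(y/t)$ decreases to $0$ as $t\to\infty$, because $g$ is
continuous and $g(0)=0$. The first integral on the right of \eqref{Gamma2} is finite for $t=t_1$.
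Indeed, $u_0\in\mathcal C_c^\infty(\R^n)$ and Jensen's inequality gives
\[
t_1\Gamma\Big(\frac{u(t_1)}{t_1}\Big)\le t_0\Gamma\Big(\frac{u_0}{t_0}\Big)
+\int_{t_0}^{t_1}\Gamma(u_t(\tau))\,d\tau .
\]
By dominated convergence, that integral tends to $0$ as $t\to\infty$. Letting then $t_1\to\infty$,
we obtain \eqref{Gamma}.

By \eqref{young} with $z=u/(2t)$ and by \eqref{Gamma}, we have
$\int b\,|g(u_t)u|\,dx\le2tD(t)+o(1)$. We now multiply the equation by $u$ and use
Lemma~\ref{le:L2} and \eqref{mu2}:
\begin{equation}\label{equi}
\int_T^{2T}\!\!\int\big(|\nabla u|^2-u_t^2\big)dx\,dt
=-\Big[\int uu_t\,dx\Big]_T^{2T}-\int_T^{2T}\!\!\int b\,g(u_t)\,u\,dx\,dt=o(T).
\end{equation}
On the other hand, $t^2u_t^2-(x\cdot\nabla u)^2=(tu_t-x\cdot\nabla u)\,Su$. So Lemma~\ref{le:L2}
gives
\[
\int\Big(u_t^2-\frac{(x\cdot\nabla u)^2}{t^2}\Big)dx=o(1).
\]
We integrate this relation over $[T,2T]$ and add it to \eqref{equi}. Since
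$0\le s/t\le1-r^2/t^2$ on the support of $u$, we find
\[
\int_T^{2T}\!\!\int\frac st\,|\nabla u|^2dx\,dt\le
\int_T^{2T}\!\!\int\Big(|\nabla u|^2-\frac{(x\cdot\nabla u)^2}{t^2}\Big)dx\,dt=o(T).
\]
Finally, $u_t^2\le2|\nabla u|^2+2t^{-2}(Su)^2$ on the support of $u$, and \eqref{interior} follows
from Lemma~\ref{le:L2}.
\end{Proof}

\begin{theorem}\label{th:tight}
Assume \eqref{hp}. Then
\begin{equation}\label{tight}
\lim_{R\to\infty}\,\limsup_{t\to\infty}\int_{\{s>R\}}\en_u\,dx=0
\qquad\mbox{and}\qquad\lim_{t\to\infty}\|\db u(t)\|=0 .
\end{equation}
\end{theorem}
\begin{Proof}
Let $0<\varepsilon<1/2$. By Lemma~\ref{le:interior} there is $T\ge t_0$ such that
$\int s\,\en_u(T,x)\,dx\le\varepsilon^3T$. Set $R=\varepsilon^2T$ and
$m(s)=\min\{1,\max\{0,s/R\}\}$. Since $u_t\,\Box u\le0$, identity \eqref{mult} and
Lemma~\ref{le:flux} give, for all $t\ge T$,
\[
\int_{\{s>R\}}\en_u(t,x)\,dx\le\frac1R\int s\,\en_u(T,x)\,dx
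+\frac1{2R}\int_T^\infty\!\!\int_{\{0<s<R\}}|\db u|^2dx\,d\tau\le\varepsilon+C\varepsilon .
\]
This proves the first assertion.

Next, fix any $R>0$ and $h\in\,]0,1]$. By \eqref{half1} for time translations,
\[
\int_{\{0<s<R\}}|\db u(t,x)|^2dx\le\frac2h\int_t^{t+h}\!\!\int_{\{0<\tau-r<R+1\}}
|\db u(\tau,x)|^2dx\,d\tau+Ch .
\]
The double integral tends to $0$ as $t\to\infty$ by Lemma~\ref{le:flux}. As $h$ is arbitrary, the
left-hand side tends to $0$ as well. The second assertion now follows from the first.
\end{Proof}

\section{Scattering}

\subsection{Asymptotic freeness}
Define the profile $V(t)\in X$ of $u$ by
\[
V(t,s,\omega)=(t-s)^{\frac{n-1}2}\,u_t\big(t,(t-s)\omega\big)\quad\mbox{if }s<t,
\qquad V(t,s,\omega)=0\quad\mbox{if }s\ge t .
\]
Then $\|V(t)\|_X=\|u_t(t)\|$ and $\partial u(t)=J_tV(t)+(0,\db u(t))$. By Theorem~\ref{th:tight},
\begin{equation}\label{profile}
\lim_{t\to\infty}\|\partial u(t)-J_tV(t)\|=0,\qquad
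\lim_{t\to\infty}\|V(t)\|_X^2=\ell:=\lim_{t\to\infty}E_u(t).
\end{equation}

\begin{lemma}\label{le:compact}
If $t_k\to\infty$, then $V(t_k)$ has a subsequence that converges in $X$.
\end{lemma}
\begin{Proof}
The profiles are bounded in $X$ and vanish for $s<0$. By \eqref{tight}, it is enough to show, for
each $R$, that the restrictions of $V(t)$ to $\{|s|<R\}$, for $t\ge t_0+R+2$, form a relatively
compact set in $L^2$. By the Riesz--Kolmogorov criterion, we need equicontinuity under rotations
in $\omega$ and under translations in $s$. The first is \eqref{half1} for rotations.

For the second, let $v_\varepsilon$ be a standard mollification of $u_t(t,\cdot)$ at scale
$\varepsilon\le1$. Then $\|v_\varepsilon\|_{H^1}\le C/\varepsilon$, and
$\|v_\varepsilon-u_t(t)\|\le C\sqrt\varepsilon$ by \eqref{half1} for space translations. In the
region $r\ge1$, the $s$-derivative of the profile of $v_\varepsilon$ has $L^2$ norm at most
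$C/\varepsilon$. Hence, for $0<|\sigma|\le1$,
\[
\|V(t,\cdot+\sigma,\cdot)-V(t)\|_{L^2(\{|s|<R\})}\le C\sqrt\varepsilon+C|\sigma|/\varepsilon .
\]
It remains to take $\varepsilon=|\sigma|^{2/3}$.
\end{Proof}

\begin{theorem}\label{th:main}
Assume \eqref{hp}. For every $(u_0,u_1)\in\mathcal H$, the finite-energy solution $u$ of \eqref{eq}
is asymptotically free. More precisely, there is a unique $F_u\in X$, called the radiation field of
$u$, such that
\begin{equation}\label{main}
\lim_{t\to\infty}\|\partial u(t)-J_tF_u\|=0,
\end{equation}
and \eqref{free} holds with $\phi=\phi_{F_u}$. For any two solutions $u$ and $\tilde u$,
\begin{equation}\label{lip}
\|F_u-F_{\tilde u}\|_X^2\le E_{u-\tilde u}(0).
\end{equation}
\end{theorem}
\begin{Proof}
By Proposition~\ref{pr:free}, \eqref{main} implies \eqref{free}. If two solutions satisfy
\eqref{main}, then \eqref{lip} holds because $E_{u-\tilde u}$ is nonincreasing. This gives the
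uniqueness of $F_u$. It also shows that the set of data for which \eqref{main} holds is closed in
$\mathcal H$: if data in this set converge, then the solutions converge in energy uniformly in time,
and the radiation fields form a Cauchy sequence.

So we may assume that the data are in $\mathcal C_c^\infty(\R^n)$. We may also translate time as in
Section 3, since this only translates $F_u$ in $s$. In view of \eqref{profile}, we must prove that
$V(t)$ converges in $X$. This is clear if $\ell=0$. Suppose then that $\ell>0$.

We claim that the damping is short range. There is $\eta>0$ such that, for all large $t$, the set
\[
\big\{(s,\omega)~:~0<s<1/\eta,\ |V(t,s,\omega)|\ge\eta\big\}
\]
has measure at least $\eta$. Otherwise $V(t_k)$ would tend to $0$ in measure on bounded sets for
some sequence $t_k\to\infty$, and Lemma~\ref{le:compact} would give $\ell=0$. For large $t$, at the
corresponding points $x$ we have $t/2\le r\le t$ and $|u_t|\ge\eta\,t^{-(n-1)/2}$. By
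Remark~\ref{re:hp}-2, there is $c>0$ such that
\[
D(t)\ge c\,\beta(t)\,t^{n-1}G\big(\eta\,t^{-\frac{n-1}2}\big)\qquad\mbox{for large }t .
\]
Since $D$ is integrable, \eqref{SR} holds, as claimed.

Now let $\psi$ be as in \eqref{psi}. For large $t$,
\[
\frac d{dt}\int\partial u\cdot\partial\psi\,dx=-\int b\,g(u_t)\,\psi_t\,dx+\int u_t\,\Box\psi\,dx .
\]
By \eqref{young} and \eqref{approx}, the right-hand side is bounded in absolute value by
$D(t)+\int b\,\Gamma(\psi_t)\,dx+O(t^{-2})$. This is integrable at infinity by \eqref{approx2}. So
$\int\partial u\cdot\partial\psi\,dx$ has a limit as $t\to\infty$. By \eqref{profile} and
\eqref{approx}, this integral equals $2\langle V(t),\Psi_s\rangle_X+o(1)$. As the functions $\Psi_s$
are dense in $X$, the profile $V(t)$ converges weakly in $X$. By Lemma~\ref{le:compact}, it
converges strongly.
\end{Proof}

\subsection{The scattering states}
The preceding proof and \eqref{lip} show that a nonzero radiation field can occur only when the
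damping is short range. In that case there are many of them. Notice that \eqref{hp} is preserved by
forward translations in time, so Theorem~\ref{th:main} applies to solutions starting at any time
$T\ge0$.

\begin{proposition}\label{pr:states}
Assume \eqref{hp} and \eqref{SR}, and let $F\in X$ and $\varepsilon>0$. For every sufficiently
large $T$, there is a solution $u$ of \eqref{eq} on $[T,\infty[$ such that
$\|F_u-F\|_X<\varepsilon$.
\end{proposition}
\begin{Proof}
By density we may take $F=\Psi_s$. Let $\psi$ be as in \eqref{psi}, and let $u$ be the solution with
data $(\psi,\psi_t)$ at time $T$. The energy of $w=u-\psi$ vanishes at time $T$ and is bounded
independently of $T$. By \eqref{young} and \eqref{approx},
\[
E_w'=-\int b\,g(u_t)(u_t-\psi_t)\,dx-\int w_t\,\Box\psi\,dx\le\int b\,\Gamma(\psi_t)\,dx+O(t^{-2}),
\]
uniformly in $T$. Hence
\[
\|F_u-F\|_X^2=\lim_{t\to\infty}E_w(t)\le\int_T^\infty\!\!\int b\,\Gamma(\psi_t)\,dx\,dt+O(T^{-1}).
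\]
The right-hand side tends to $0$ as $T\to\infty$ by \eqref{approx2}.
\end{Proof}

\begin{corollary}\label{co:power}
Let $n\ge2$ and $p>1+2/(n-1)$. For every $(u_0,u_1)\in\mathcal H$, the solution of \eqref{power}
satisfies \eqref{free} for a unique free wave $\phi$. The map
$(u_0,u_1)\mapsto(\phi(0),\phi_t(0))$ is $1$-Lipschitz on $\mathcal H$, and it is nonzero on a
nonempty open set.
\end{corollary}
\begin{Proof}
Apply Theorem~\ref{th:main} and Example~\ref{exa:power} with $\delta=0$. The last assertion follows
from Proposition~\ref{pr:states}, because \eqref{power} is invariant under time translations.
\end{Proof}

\subsection{Failure of scattering}\label{se:failure}
Assumption \eqref{hp}\,$(iii)$ cannot be removed, even for linear dampings. The reason is that a
very strong damping reflects waves instead of absorbing them.

\begin{example}\rm
Let $g(y)=y$, and fix nonzero smooth data supported in the unit ball. For $k\ge0$ set
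$T_k=2^{k+1}-2$ and $R_k=T_k+1=T_{k+1}/2$. Let $\chi_k(x)$ be a smooth function that vanishes for
$|x|\le R_k$ and is positive elsewhere. Let $\theta_k(t)$ be smooth and nonincreasing, positive for
$t<T_{k+1}$ and zero afterwards. For any positive constants $B_k$, the locally finite sum
\[
b(t,x)=e^{-t}+\sum_{k\ge0}B_k\,\theta_k(t)\,\chi_k(x)
\]
satisfies \eqref{hp}\,$(ii)$. The solution $u$ vanishes for $|x|>t+1$. So the $k$-th term of the sum
acts on $u$ only during $[T_k,T_{k+1}]$, and we can choose the constants $B_k$ one after the other.

Suppose that $B_0,\dots,B_{k-1}$ are fixed, and let $B_k\to\infty$. On $[T_k,T_{k+1}]$ the energy
stays bounded and $\iint\theta_k\chi_ku_t^2\,dx\,dt=O(1/B_k)$. Hence any weak limit of $u$ is
independent of time for $|x|>R_k$, and therefore vanishes there. This limit is thus the solution of
$\Box w+e^{-t}w_t=0$ in the ball $\{|x|<R_k\}$, with Dirichlet boundary conditions and with the data
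of $u$ at time $T_k$. Its energy at time $T_{k+1}$ is at least $e^{-2\gamma_k}E_u(T_k)$, where
$\gamma_k=\int_{T_k}^{T_{k+1}}e^{-t}dt$.

In this ball $u_{tt}$ is bounded in $H^{-1}$, so $\partial u(T_{k+1})$ converges weakly in $L^2$ of
the ball to $\partial w(T_{k+1})$. By lower semicontinuity, we can choose $B_k$ so large that
\[
\int_{\{|x|<R_k\}}\en_u(T_{k+1},x)\,dx\ge e^{-3\gamma_k}E_u(T_k).
\]
Since $\sum_k\gamma_k=1$, the energy of $u$ in $\{|x|<t/2\}$ is at least $e^{-3}E_u(0)$ at each of
the times $t=T_{k+1}$. For a free wave, the energy in this region tends to zero, by \eqref{main}
with $g=0$. Consequently, $u$ is not asymptotically free.
\end{example}

\begin{remark}\rm
The continuity of $g$ at the origin is needed too. If $g$ is the multivalued sign function and
$b\equiv1$, then every $u_0\in\mathcal C_c^\infty(\R^n)$ with $|\Delta u_0|\le1$ is a stationary
solution. We do not know whether Theorem~\ref{th:main} holds when $g$ is not odd, for instance for
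the one-sided damping $g(y)=\max\{y,0\}$. Our proof uses compactness and gives no rate of
convergence in \eqref{free}.
\end{remark}

\end{document}
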